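\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\calP}{\mathcal P}
\newcommand{\calW}{\mathcal W}
\newcommand{\calD}{\mathcal D}
\newcommand{\calO}{\mathcal O}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tmix}{t_{\rm mix}}

\title{\bf Droplets, interfaces and tunnelling on the critical surface of the $q>4$ random-cluster model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact exponential cost of phase separation in the critical random-cluster model on the square lattice, for every $q>4$ and every anisotropy. In the disordered phase, a large cluster costs the perimeter of its convex hull, measured with half the inverse correlation length. On a torus, we deduce the surface-order large deviations of the energy and show that the minority phase forms a Wulff droplet or a winding band. We also determine the exponential rate of the mixing time of the Glauber dynamics. Consequences for Potts models and for the Swendsen--Wang dynamics are given.
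\end{abstract}

\section{Introduction}

\subsection{Motivation}

The random-cluster model on a finite graph gives to a set $\omega$ of \emph{open} edges a probability proportional to
\[
q^{\#\text{clusters}}\prod_{e\in\omega}\frac{p_e}{1-p_e}.
\]
For integer $q$ it encodes the $q$-state Potts model; see \cite{Gri06}. Beffara, Duminil-Copin and Smirnov \cite{BDS15} located the critical weights on isoradial graphs for $q\ge4$. On the square lattice, with horizontal and vertical weights $p_h$ and $p_v$, their critical surface is
\begin{equation}\label{crit}
\frac{p_h}{1-p_h}\cdot\frac{p_v}{1-p_v}=q.
\end{equation}
The case $p_h=p_v$ had been treated in \cite{BD12}. They also asked about the order of the transition. It is now known to be of first order for every $q>4$ \cite{DGHMT21,DLM18,RS20}: on the surface \eqref{crit}, a disordered phase $\phi^0$ coexists with an ordered phase $\phi^1$. In the isotropic case, D'Alimonte \cite{DA26} has proved Baxter's formulas for the jumps, and Dober, Glazman and Ott \cite{DGO1,DGO2} have described the interface between the two phases and proved wetting.

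The next problem is to understand how the system passes from one phase to the other. What does a droplet of one phase cost inside the other, and what is its shape? How unlikely are the intermediate energies? How long does a local dynamics take to cross them? The physics literature has precise predictions, which are the basis of multicanonical simulations \cite{BN92,BJ92}.

For the Ising model below its critical temperature, these questions are answered by the theory of Dobrushin, Koteck\'y and Shlosman \cite{DKS92,Shl89} and its extension to all subcritical temperatures \cite{Iof95,IS98,CP00}. For the dynamics, see \cite{Mar94,CGMS96}. There are similar results for percolation \cite{ACC90}, for mixing random-cluster measures \cite{Ale01}, and at low temperature for a model without spin-flip symmetry \cite{BP03}. For the critical Potts model, the mixing time on the torus is known to be exponential in the side length. This was shown in \cite{BCT12} for large $q$ and in \cite{GL18} for all $q>4$, without identifying the rate.

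The existing non-perturbative proofs do not apply at a first-order point. They cut the boundary of a droplet into short paths and estimate each path by a two-point function. Here a long open path in the disordered phase is bordered by \emph{two} interfaces, whereas a droplet is bordered by one. The probability of a circuit is therefore much larger than the product of the probabilities of its pieces.

In this article we answer the three questions, with exact constants, for all $q>4$.

\subsection{Statement of the results}

Throughout, $q>4$ and \eqref{crit} holds. Define the inverse correlation length and the \emph{surface tension} by
\[
\nu(x)=\lim_{n\to\infty}-\tfrac1n\log\phi^0\big[0\leftrightarrow\lfloor nx\rfloor\big],
\qquad \tau=\nu/2 .
\]
Both are norms on $\bbR^2$. For a bounded set $X$, let $\calP(X)$ be the $\tau$-length of the boundary of its convex hull, a segment being counted twice. Let $\calC{}_0$ denote the cluster of the origin.

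\begin{theorem}\label{thm:hull}
For every $\eta>0$ there exists $C<\infty$ such that
\[
\phi^0[\calP(\mathcal C_0)\ge s]\le Ce^{-(1-\eta)s}\qquad\text{for all }s\ge0.
\]
Moreover, for every finite set $X\subset\bbR^2$,
\[
\lim_{L\to\infty}-\tfrac1L\log\phi^0\big[\text{the points }\lfloor Lx\rfloor,\ x\in X,\text{ lie in one cluster}\big]=\calP(X).
\]
\end{theorem}

For comparison, several distant points in subcritical percolation are joined along a Steiner tree \cite{CG09}.

By Wulff's theorem, $\calP$ has a unique minimizer $\calW$ among convex sets of area one, up to translations. Set $w=\calP(\calW)$, so that
\begin{equation}\label{iso}
\calP(X)\ge w\,|\conv X|^{1/2}.
\end{equation}
The behavior of this shape as $q\searrow4$ is studied in \cite{MM26}.

Fix a sublattice $\Lambda\subset\bbZ^2$ of finite index $|\Lambda|$. Let $\phi_L$ be the random-cluster measure on the torus $\bbT_L=\bbZ^2/L\Lambda$, which has $n_L=|\Lambda|L^2$ vertices. Let $\rho_0<\rho_1$ be the mean numbers of open edges per vertex under $\phi^0$ and $\phi^1$. The quantity
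\[
\alpha(\omega)=\frac{|\omega|/n_L-\rho_0}{\rho_1-\rho_0}
\]
is the proportion of ordered phase suggested by the number $|\omega|$ of open edges. Finally, for $a\in(0,1)$, set
\[
\nu_\Lambda=\min_{u\in\Lambda\setminus\{0\}}\nu(u),\qquad
I(a)=\min\Big\{w\sqrt{a|\Lambda|},\ \nu_\Lambda,\ w\sqrt{(1-a)|\Lambda|}\Big\}.
\]

\begin{theorem}\label{thm:torus}
For every $a\in(0,1)$,
\[
\lim_{\varepsilon\to0}\limsup_{L\to\infty}\Big|\tfrac1L\log\phi_L\big[|\alpha-a|\le\varepsilon\big]+I(a)\Big|=0,
\]
and $\max I=I(1/2)=\nu_\Lambda$.

Fix $\eta>0$, take $\varepsilon>0$ small enough, and condition on $|\alpha-a|\le\varepsilon$. The following statements hold with probability tending to one.
\begin{enumerate}
\item If $w\sqrt{a|\Lambda|}<\nu_\Lambda$, one cluster is within Hausdorff distance $\eta L$ of a translate of $L\sqrt{a|\Lambda|}\,\calW$, and every other cluster has diameter at most $\eta L$.
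\item If $w\sqrt{(1-a)|\Lambda|}<\nu_\Lambda$, the same holds for dual clusters, with $1-a$ in place of $a$.
\item If $\nu_\Lambda$ is strictly smaller than both quantities, an open circuit and a dual-open circuit wind around the torus, in a direction $u$ such that $\nu(u)=\nu_\Lambda$.
\end{enumerate}
\end{theorem}

The \emph{Glauber dynamics} resamples each edge at rate one, according to its conditional law given the other edges. Let $\tmix(L)$ be its mixing time on $\bbT_L$.

\begin{theorem}\label{thm:mix}
We have $\displaystyle\lim_{L\to\infty}\tfrac1L\log\tmix(L)=\nu_\Lambda$.
\end{theorem}

\paragraph{Application to Potts models.}
Take $p_h=p_v=p_c=\sqrt q/(1+\sqrt q)$.

\begin{corollary}\label{cor:potts}
Consider the critical Potts model with $q\ge5$ colors on $\bbT_L$, and let $M$ be the number of monochromatic edges. The large deviation estimate of Theorem~\ref{thm:torus} holds with $p_cM$ in place of $|\omega|$. The mixing time of the Swendsen--Wang dynamics is $\exp[(\nu_\Lambda+o(1))L]$. If $\Lambda$ is spanned by $(1,1)$ and $(1,-1)$, then
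\[
\nu_\Lambda=2\lambda+4\sum_{k\ge1}\frac{(-1)^k}{k}\tanh(k\lambda),
\qquad\text{where }\cosh\lambda=\frac{\sqrt q}2 .
\]
\end{corollary}

In particular, the interface tension read from the dip of the energy histogram is half the inverse correlation length of the disordered phase, as predicted by Borgs and Janke \cite{BJ92}. The factor one half expresses complete wetting, which goes back to \cite{MMRS91} for large $q$.

\medskip
The proofs rest on two ideas. The first is to nest a droplet of one phase just inside a droplet of the other. This produces a thin ring, whose cost is known from the two-point function. By self-duality the two droplets cost the same, and this determines the cost of each. The second idea is a comparison between the clusters of a graph and those of its covers, which transfers estimates from the plane to cylinders and tori.

\subsection{Open questions}

\paragraph{1.}
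Self-duality is used in Sections~\ref{sec:proof} and~\ref{sec:cyl}, so our results do not cover general isoradial graphs. They also leave open the conjecture, recalled in \cite{BDS15}, that the transition is of first order for $q>4$ on every planar lattice.

\medbreak
\textbf{Question 1.} Extend Theorems~\ref{thm:hull}--\ref{thm:mix} to all periodic isoradial graphs.

\paragraph{2.}
We only identify leading exponential orders.

\medbreak
\textbf{Question 2.} Find the polynomial corrections to $\tmix(L)$ and the fluctuations of the droplet.

\paragraph{Organization of the paper.}
Section~\ref{sec:basic} collects the facts that we use. Section~\ref{sec:cover} contains the comparison between a graph and its covers. Theorem~\ref{thm:hull} is proved in Section~\ref{sec:proof}. Section~\ref{sec:cyl} deals with winding interfaces, and the other results are proved in Section~\ref{sec:rest}.

\section{Basic features of the model}\label{sec:basic}

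We refer to \cite{Gri06} for the general theory. The constants $c,C>0$ may change from line to line. The symbol $o(1)$ refers to $L\to\infty$, all other parameters being fixed.

\paragraph{Measures.}
Write $t_e=p_e/(1-p_e)$, and let $\phi_G$ be the random-cluster measure on a finite graph $G$. For $A\subset\bbR^2$, let $\phi^0_A$ and $\phi^1_A$ be the measures on the edges contained in $A$ when all other edges are respectively closed and open. These are the \emph{free} and \emph{wired} measures. Their infinite-volume limits are $\phi^0$ and $\phi^1$.

\paragraph{Monotonicity and exploration.}
All these measures satisfy the FKG inequality, and they increase stochastically when more outside edges are open. In particular $\phi^0_A\preceq\phi^0$ and $\phi^1\preceq\phi^1_A$.

Given the clusters that meet a fixed set of vertices, the configuration on the remaining subgraph has the free law. Given the outermost open circuit around a fixed set, the configuration inside has the wired law. The same holds for the region above the lowest open circuit around a cylinder.

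\paragraph{Finite energy.}
For a fixed set $F$ of edges and an event $\mathcal A$, the event $\{\omega\setminus F:\omega\in\mathcal A\}$ has probability at least $e^{-C|F|}$ times that of $\mathcal A$.

\paragraph{Duality.}
A dual edge is open in $\omega^*$ when the edge it crosses is closed in $\omega$. Planar duality exchanges free and wired measures. By \eqref{crit}, the dual model has the same horizontal and vertical weights as the original one. We identify the two lattices through a translation by $(\frac12,\frac12)$. Thus $\phi^1$ is dual to $\phi^0$, and $\rho_0+\rho_1=2$.

\paragraph{The first-order transition.}
We use the following theorem, proved in \cite{DGHMT21} for $p_h=p_v$ and in \cite[Theorem 1.2]{DLM18} for all periodic isoradial graphs. For $q>4$,
\begin{equation}\label{input}
\phi^1[0\leftrightarrow\infty]>0
\qquad\text{and}\qquad
\phi^0[\diam\mathcal C_0\ge n]\le Ce^{-cn}.
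\end{equation}
It follows that $\rho_0<\rho_1$. By the FKG inequality, $\nu$ exists, is a norm, and satisfies
\begin{equation}\label{two}
\phi^0[0\leftrightarrow x]\le e^{-\nu(x)}.
\end{equation}
Conversely, fix $x,x'\in\bbR^2$ and $\delta>0$, and let $A$ be the $\delta L$-neighborhood of the segment $[Lx,Lx']$. Then
\begin{equation}\label{thin}
\phi^0_A\big[\lfloor Lx\rfloor\leftrightarrow\lfloor Lx'\rfloor\big]\ge e^{-L(\nu(x'-x)+o(1))}.
\end{equation}
Indeed, $\phi^0[0\leftrightarrow z]$ is the increasing limit of the same probability in free boxes. One fixes a long vector $z$ nearly parallel to $x'-x$, and concatenates translates of this local event by the FKG inequality.

\paragraph{Topology on the torus.}
A cluster \emph{winds} if it contains a non-contractible circuit. Exactly one of the following events occurs on $\bbT_L$.
\begin{itemize}
\item $A_0$: no cluster winds.
\item $A_2$: no dual cluster winds.
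\item $A_1$: some cluster and some dual cluster wind.
\end{itemize}
On $A_1$, all non-contractible open circuits have the same homotopy class $\pm Lu$, with $u$ primitive in $\Lambda$. We call $u$ the \emph{direction} of the configuration. Euler's formula gives
\begin{equation}\label{dual}
\phi_L[\omega^*]=q^{1-i}\phi_L[\omega]\qquad\text{for }\omega\in A_i .
\end{equation}
Note also that $\alpha(\omega^*)=1-\alpha(\omega)$.

\section{A comparison inequality for covering graphs}\label{sec:cover}

For Bernoulli percolation, the next lemma is the covering argument of Benjamini and Schramm \cite{BS96}.

\begin{lemma}\label{lem:cover}
Let $\pi:\tilde G\to G$ be a covering of a finite graph $G$, each edge of $\tilde G$ carrying the weight of its projection. Let $G'$ be a finite subgraph of $\tilde G$ and $\tilde x$ a vertex of $G'$. For a configuration $\omega$ on $G$, let $\tilde{\mathcal C}$ be the cluster of $\tilde x$ in $\pi^{-1}(\omega)$. Let $\calD$ be the event that $\tilde{\mathcal C}\subset G'$ and $\pi$ is injective on $\tilde{\mathcal C}$. Then, for every nonnegative increasing function $g$ of connected subgraphs,
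\[
\phi_G\big[g(\tilde{\mathcal C})\mathbf 1_\calD\big]\le\phi_{G'}\big[g(\mathcal C_{\tilde x})\big].
\]
\end{lemma}

\begin{proof}
The event $\calD$ is decreasing. We prove the inequality for $\phi_G[\,\cdot\mid\calD]$, by exploring the cluster in $G$ and in $G'$ simultaneously.

A \emph{state} consists of a connected subgraph $O\ni\tilde x$ of $G'$ and a set $F$ of edges of $\tilde G$ incident to $O$. We require that $\pi$ be injective on the vertices of $O$ and on the edges of $O\cup F$. Let $P$ be the measure $\phi_G$ conditioned on $\calD$, on $\pi(O)$ being open and on $\pi(F)$ being closed. Let $P'$ be $\phi_{G'}$ conditioned on $O$ being open and $F$ being closed. Edges outside $G'$ are regarded as closed under $P'$.

We show that $P[g(\tilde{\mathcal C})]\le P'[g(\mathcal C_{\tilde x})]$ for all states and all $g$. The proof is by induction on the number of edges of $G$ outside $\pi(O\cup F)$.

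Suppose that every edge incident to $O$ projects into $\pi(O\cup F)$. Then $\tilde{\mathcal C}=O$ under $P$, while $\mathcal C_{\tilde x}\supset O$ under $P'$, and we are done.

Otherwise, choose an edge $\tilde e=\tilde y\tilde z$, with $\tilde y\in O$, whose projection $e$ has not been revealed. Let $p$ be the $P$-probability that $e$ is open, and $p'$ the $P'$-probability that $\tilde e$ is open. We claim that $p\le p'$. This is clear if $\tilde e\notin G'$, since then $p=0$.

Assume that $\tilde e\in G'$, and consider the effect of opening $e$ in a configuration of $\calD$. If $\tilde z\in\tilde{\mathcal C}$, the weight is multiplied by $t_e$. If $\pi(\tilde z)\notin\pi(\tilde{\mathcal C})$, it is multiplied by $t_e/q$. In the remaining case, the new configuration is not in $\calD$. Hence
\[
\frac p{1-p}\le t_e\Big(\frac1q+\Big(1-\frac1q\Big)P\big[\tilde z\in\tilde{\mathcal C}\mid e\text{ closed}\big]\Big).
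\]
For $P'$, the corresponding relation is an equality. The induction hypothesis, applied to the state $(O,F\cup\{\tilde e\})$ and to the indicator that the cluster contains $\tilde z$, gives $p\le p'$.

Now apply the induction hypothesis to the states obtained by revealing $e$:
\[
P[g]\le p\,P'[g\mid\tilde e\text{ open}]+(1-p)\,P'[g\mid\tilde e\text{ closed}].
\]
The first term is omitted if $p=0$. The right-hand side is at most $P'[g]$, by the FKG inequality and $p\le p'$.
\end{proof}

A non-winding cluster of a cylinder or a torus is identified with any of its lifts to $\bbZ^2$.

\begin{corollary}\label{cor:many}
Let $G$ be a finite subgraph of $\bbZ^2$, of a cylinder or of a torus. For vertices $x_1,\dots,x_m$ and nonnegative increasing functions $g_1,\dots,g_m$,
\begin{equation}\label{distinct}
\phi_G\Big[\prod_ig_i(\mathcal C_{x_i})\,;\ \text{the }\mathcal C_{x_i}\text{ are distinct and do not wind}\Big]
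\le\prod_i\phi^0[g_i(\mathcal C_{x_i})].
\end{equation}
Consequently, if $g$ is nonnegative, increasing and translation invariant, and $V$ is a set of vertices, then
\begin{equation}\label{moment}
\phi_G\Big[\prod_{\mathcal C}\big(1+g(\mathcal C)\big)\Big]\le\big(1+\phi^0[g(\mathcal C_0)]\big)^{|V|},
\end{equation}
where the product is over the non-winding clusters that meet $V$.
\end{corollary}

\begin{proof}
For \eqref{distinct}, reveal the clusters one at a time. At each step, apply Lemma~\ref{lem:cover} to the remaining graph and its preimage in $\bbZ^2$. For \eqref{moment}, expand the product and choose a vertex of $V$ in each cluster.
\end{proof}

\section{Proof of Theorem~\ref{thm:hull}}\label{sec:proof}

For a compact convex set $Q$, let $Q^\varepsilon$ be its $\varepsilon$-neighborhood. Then $\calP(Q^\varepsilon)=\calP(Q)+C\varepsilon$. Let $\calO(A)$ be the event that an open circuit surrounds $A$, and $\calO^*(A)$ the event that a dual-open circuit does.

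\begin{proposition}\label{prop:lower}
For every compact convex set $Q$ with non-empty interior and every $\varepsilon>0$,
\[
\phi^0_{LQ^{4\varepsilon}}[\calO(LQ)]\ge\exp\big[-L(\calP(Q)+C\varepsilon+o(1))\big].
\]
\end{proposition}

\begin{proof}
Call the left-hand side $U$. We estimate the probability of
\[
\mathcal E=\calO(LQ^{2\varepsilon})\cap\big\{\text{a dual-open circuit contained in }LQ^{2\varepsilon}\text{ surrounds }LQ^{\varepsilon/2}\big\}
\]
under $\phi^0_{LQ^{3\varepsilon}}$ in two ways.

First, reveal the clusters that meet $LQ^\varepsilon$. By \eqref{input}, with probability tending to one they all lie in $LQ^{3\varepsilon/2}$. Their outer boundary then provides the dual circuit, and the conditional law dominates the free measure on the annulus $L(Q^{3\varepsilon}\setminus Q^{2\varepsilon})$. Choose a convex polygon in the interior of $Q^{3\varepsilon}\setminus Q^{2\varepsilon}$ that surrounds $Q^{2\varepsilon}$. Its $\nu$-length is at most $2\calP(Q^{3\varepsilon})$. Applying \eqref{thin} to its sides and using the FKG inequality, we find
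\[
\phi^0_{LQ^{3\varepsilon}}[\mathcal E]\ge\exp\big[-L(2\calP(Q)+C\varepsilon+o(1))\big].
\]

Second, condition on the outermost open circuit around $LQ^{2\varepsilon}$. The law inside it dominates $\phi^1_{LQ^{3\varepsilon}}$. Therefore
\[
\phi^0_{LQ^{3\varepsilon}}[\mathcal E]\le
\phi^0_{LQ^{3\varepsilon}}[\calO(LQ^{2\varepsilon})]\cdot
\phi^1_{LQ^{3\varepsilon}}[\calO^*(LQ^{\varepsilon/2})].
\]
The first factor is at most $U$ by monotonicity. So is the second, by self-duality. Comparing the two estimates gives the claim.
\end{proof}

For the upper bound, the cluster may be very irregular. We place a dual copy of it inside a convex ordered droplet. The copy comes close to the boundary of the droplet at its extreme points, so the ring between them can be cut there at little cost.

\begin{proposition}\label{prop:upper}
For every compact convex set $Q$ and every $\eta>0$, there is a neighborhood $\mathcal N$ of $Q$ in the Hausdorff metric such that, for $L$ large,
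\[
\phi^0\big[L^{-1}\conv\mathcal C_0\in\mathcal N\big]\le\exp[-L(\calP(Q)-\eta)].
\]
\end{proposition}

\begin{proof}
If $Q$ is a point or a segment, this follows from \eqref{two} and a union bound. Assume that $Q$ has non-empty interior. Choose extreme points $y_1,\dots,y_m$ of $Q$, in cyclic order and with $m\ge3$, such that
\[
\sum_i\tau(y_{i+1}-y_i)\ge\calP(Q)-\eta/4 .
\]
Let $\varepsilon>0$ be small, depending on $Q$, $\eta$ and the $y_i$. Let $\mathcal A$ be the increasing event that some connected set of open edges in $LQ^\varepsilon$ meets all the balls $B(Ly_i,\varepsilon L)$. Set $\beta=\phi^0_{LQ^\varepsilon}[\mathcal A]$.

Suppose that $\mathcal N$ is small enough and that $L^{-1}\conv\mathcal C_0\in\mathcal N$. Then $\mathcal C_0$ is contained in $LQ^\varepsilon$. It also meets all the balls, because the $y_i$ are extreme. By revealing the clusters that leave $LQ^\varepsilon$, we see that the probability in the statement is at most $\beta$.

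\medskip\noindent\emph{Building a ring.}
We work under $\phi^0_D$, where $D=LQ^{6\varepsilon}$. By Proposition~\ref{prop:lower}, the event $\calO(LQ^{2\varepsilon})$ has probability at least $\exp[-L(\calP(Q)+C\varepsilon+o(1))]$. Condition on the outermost such circuit $\Gamma$. The dual configuration inside $\Gamma$ has a free law. By self-duality and monotonicity, with conditional probability at least $\beta$ there is a connected dual-open set $K$ in the interior of $LQ^{2\varepsilon}$ that meets all the closed balls $B_i=B(Ly_i,7\varepsilon L)$.

Now close all edges that meet one of the circles $\partial B_i$. By finite energy, this costs a factor at most $e^{Cm\varepsilon L}$. We claim that the resulting configuration has $m$ distinct clusters, the $i$-th of which comes within distance $2$ of both $B_i$ and $B_{i+1}$.

\medskip\noindent\emph{Proof of the claim.}
Draw a segment $s_i$ from $Ly_i$ to $\partial D$, along an outer normal of $LQ$. It is contained in $B_i$. Draw a similar segment $s_i'$ from a fixed boundary point of $LQ$ lying strictly between $Ly_i$ and $Ly_{i+1}$. For $\varepsilon$ small, the balls are disjoint, they avoid the segments $s_j'$, and the sector between $s_i$ and $s_{i+1}$ meets only $B_i$ and $B_{i+1}$.

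In this sector, $\Gamma$ contains an arc $\Gamma_i$ that runs from $\partial B_i$ to $\partial B_{i+1}$ outside the balls. This arc crosses $s_i'$. It remains open after the modification, apart from its end edges.

The set $Z=K\cup\bigcup_i(B_i\cap D)$ is connected and contains the outer endpoints of all the $s_i$. No open path starting outside the balls meets it. Suppose that $\Gamma_i$ and $\Gamma_j$ lie in the same cluster, with $i\ne j$. Following $s_i'$ and $s_j'$ outwards, we obtain a curve in $D\setminus Z$ between the outer endpoints of these two segments. This curve separates the outer endpoint of $s_{i+1}$ from that of $s_{j+1}$. That contradicts the connectedness of $Z$, and the claim is proved.

\medskip
By \eqref{distinct}, \eqref{two} and a union bound over endpoints, the event in the claim has probability at most
\[
\exp\Big[-L\Big(\sum_i\nu(y_{i+1}-y_i)-Cm\varepsilon-o(1)\Big)\Big].
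\]
Since $\nu=2\tau$, we conclude that
\[
\beta\,e^{-L\calP(Q)}\le\exp\big[-L\big(2\calP(Q)-\eta/2-Cm\varepsilon-o(1)\big)\big].
\]
It remains to take $\varepsilon$ small, $m$ being fixed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
By \eqref{input}, there is $R$ such that $\phi^0[\mathcal C_0\not\subset B(0,Rs)]\le e^{-s}$ for $s$ large. The family of compact convex sets $Q\subset B(0,R)$ with $\calP(Q)\ge1$ is compact. Cover it by finitely many of the neighborhoods given by Proposition~\ref{prop:upper}, and take $L=s$. This proves the first statement, and hence the upper bound on the probability in the second.

For the lower bound, apply Proposition~\ref{prop:lower} to $Q=(\conv X)^\varepsilon$ and condition on the outermost circuit. The law inside dominates $\phi^1$. By the FKG inequality, all the points $\lfloor Lx\rfloor$ are then connected to the circuit with probability at least $\phi^1[0\leftrightarrow\infty]^{|X|}>0$. Finally let $\varepsilon\to0$.
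\end{proof}

\section{Winding interfaces}\label{sec:cyl}

Fix $u\in\bbZ^2\setminus\{0\}$ and consider the cylinder $\bbZ^2/Lu\bbZ$. The \emph{height} of a point is its signed distance to the line $\bbR u$. The \emph{band} $B[y,y']$ consists of the edges whose midpoints have height in $[y,y']$.

Write $\phi^0_{[y,y']}$ for the free measure on this band. Write $\phi^{10}_{[y,y']}$ for the measure obtained when all edges below the band are open and all edges above it are closed. In this section, circuits are always understood to wind around the cylinder.

The next lemma shows that an interface can be moved in either direction at a subexponential cost. It plays the role of the pushing lemma of \cite{DT20}.

\begin{lemma}\label{lem:push}
Fix $0<\delta<R$. Uniformly for $\delta L\le y'-y\le RL$, each of the following events has $\phi^{10}_{[y,y']}$-probability at least $e^{-o(L)}$:
\begin{itemize}
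\item $B[y'-\delta L,y']$ contains an open circuit;
\item $B[y,y+\delta L]$ contains a dual-open circuit.
\end{itemize}
\end{lemma}

\begin{proof}
A half-turn about a point of $(\frac14,\frac14)+\frac12\bbZ^2$ maps the lattice to its dual. Suppose first that such a point has height $(y+y')/2$. Then duality composed with this half-turn preserves $\phi^{10}_{[y,y']}$.

Let $M$ be the middle third of the band. By symmetry, $M$ contains an open circuit with the same probability as it contains a dual-open one. We show that this probability is at least $e^{-o(L)}$.

A \emph{crossing} is a path in $M$ from its bottom to its top. There is an open circuit in $M$ exactly when there is no dual-open crossing, and the same holds with the roles exchanged. Let $N$ be the number of clusters of $\omega\cap M$ that contain a crossing.

We first check that the expectation of $N$ is $o(L)$. If not, since $N\le CL$, there is $\varepsilon>0$ such that $N\ge\varepsilon L$ with probability at least $\varepsilon$, along a subsequence. Each crossing cluster visits every height in $M$, up to a bounded error. So a positive proportion of the vertices in the middle half of $M$ lie within distance $C/\varepsilon$ of two distinct crossing clusters. Center the configuration at a uniformly chosen vertex of this middle half and take a weak limit. We obtain a translation-invariant measure on $\bbZ^2$, with finite energy, which has two infinite clusters with positive probability. This contradicts the theorem of Burton and Keane \cite{BK89}.

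Fix a large integer $k$ and an arc $S$ of length $k|u|$ at the bottom of $M$. Consider about $L/(3k)$ well-separated translates of $S$ by multiples of $u$. Suppose that, from each of $m$ of these translates, there start both an open crossing and a dual-open crossing. Choosing the two types alternately shows that $N\ge\lfloor m/2\rfloor$. Thus the probability that crossings of both types start from $S$ tends to zero.

For $L$ large, one of the two types is therefore absent with probability at least $1/3$. Cover the bottom of $M$ by $\lceil L/k\rceil$ translates of $S$ and apply the FKG inequality. With probability at least $3^{-\lceil L/k\rceil}$, there is no crossing of this type at all. Since $k$ is arbitrary, this gives the bound $e^{-o(L)}$ for circuits in $M$, first for one type and then, by symmetry, for both.

In general, the symmetry assumption can be met by decreasing $y'$, or by increasing $y$, by a bounded amount. The first change only makes open circuits less likely, and the second does the same for dual-open circuits.

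Finally, let $y_1=y+(y'-y)/3$ and condition on the lowest open circuit in $B[y_1,y']$. The law above it dominates $\phi^{10}_{[y_1,y']}$, so the argument can be repeated in this smaller band. A bounded number of repetitions gives the first statement. The second is obtained in the same way.
\end{proof}

\begin{proposition}\label{prop:band}
Fix $0<\delta<R$. Uniformly for $2\delta L\le y'-y\le RL$,
\begin{align}
\phi^0_{[y,y']}\big[\text{both $B[y,y+\delta L]$ and $B[y'-\delta L,y']$ contain an open circuit}\big]&\ge e^{-L(\nu(u)+o(1))},\label{bandlow}\\
\phi^0_{[y,y']}\big[\text{there is an open circuit}\big]&\le e^{-L(\nu(u)-o(1))}.\label{bandup}
\end{align}
\end{proposition}

\begin{proof}
Split a turn around the cylinder into three segments and apply \eqref{thin} to each of them. This produces an open circuit in $B[y,y+\delta L]$ with probability at least $e^{-L(\nu(u)+o(1))}$. Given the lowest such circuit, the law above it dominates $\phi^{10}_{[y,y']}$. Lemma~\ref{lem:push} now gives \eqref{bandlow}.

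For \eqref{bandup}, fix $\varepsilon>0$ and condition on the lowest open circuit $\Gamma$. Let $z$ be a vertex of $\Gamma$ of maximal height $Y$. Above height $Y+1$, the conditional law is dominated by $\phi^{10}_{[Y+1,y']}$. By Lemma~\ref{lem:push}, with conditional probability at least $e^{-o(L)}$ there is a dual-open circuit above $\Gamma$ and below height $Y+2\varepsilon L$. (If $y'\le Y+\varepsilon L+1$, the top of the band serves this purpose.)

Take a straight lattice path that goes upwards from $z$ to height $Y+3\varepsilon L$, and close all edges incident to it. By finite energy and a union bound over $z$, this costs a factor at most $e^{C\varepsilon L+o(L)}$.

Any open circuit in the cluster of $\Gamma$ lies weakly above $\Gamma$ and below the dual-open circuit, so it meets the straight path. After the modification, the cluster of $\Gamma\setminus\{z\}$ therefore does not wind. Its lift contains two vertices that differ by $Lu+O(1)$. By \eqref{distinct} and \eqref{two}, such a cluster exists with probability at most $e^{-L(\nu(u)-o(1))}$. Let $\varepsilon\to0$.
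\end{proof}

\begin{proposition}\label{prop:A1}
We have $\phi_L[A_1]\le e^{-L(\nu_\Lambda-o(1))}$. The directions $u$ with $\nu(u)>\nu_\Lambda$ contribute at most $e^{-L(\nu_\Lambda+c)}$. Moreover, $\phi_L[A_0]\to1/(1+q)$.
\end{proposition}

\begin{proof}
Let $F$ be the set of the $O(L)$ edges that meet the boundary of a fundamental parallelogram. The clusters of $\omega\setminus F$ do not wind. Call those that touch $F$ \emph{pieces}, and let $\Sigma$ be the sum of $1+\diam\mathcal C$ over all pieces.

By finite energy, the law of $\omega\setminus F$ has density at most $e^{CL}$ with respect to the free measure on $\bbT_L\setminus F$. By \eqref{moment} and \eqref{input}, we get $\phi_L[e^{c\Sigma}]\le e^{CL}$. Choose $R$ such that
\[
\phi_L[\Sigma>RL]\le e^{-L(\nu_\Lambda+1)}.
\]

Suppose that $A_1$ occurs with direction $u$ and that $\Sigma\le RL$. Any two vertices of a winding cluster are joined by an open path that visits each piece at most once. The lift of this path has displacement at most $RL$. It follows that $|u|\le3R$. It also follows that the cluster lifts isomorphically to the cylinder $\bbZ^2/Lu\bbZ$, within height $RL$ of any one of its vertices.

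For each of the finitely many possible $u$, apply Lemma~\ref{lem:cover} to the covering of the torus by this cylinder, with $G'$ a band of height $3RL$. A union bound over the starting vertex, together with \eqref{bandup}, bounds the contribution of $u$ by $e^{-L(\nu(u)-o(1))}$. This proves the first two assertions. The last one follows from \eqref{dual}.
\end{proof}

\section{Proofs of the remaining theorems and of the corollary}\label{sec:rest}

\subsection{Phase separation on the torus}

Let $r=L^{1/8}$, and call a path \emph{long} if its diameter is at least $r$. Tile $\bbT_L$, up to a region of area $o(L^2)$, by square blocks of side $b=\lfloor L^{1/4}\rfloor$. The \emph{density} of a block is its number of open edges divided by $b^2$. For $\theta>0$, a block is \emph{$\theta$-regular} if the following three conditions hold:
\begin{itemize}
\item its density lies in $[\rho_0-\theta,\rho_1+\theta]$;
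\item its density is at most $\rho_0+\theta$, unless it contains a long open path;
\item its density is at least $\rho_1-\theta$, unless it contains a long dual-open path.
\end{itemize}

\begin{lemma}\label{lem:blocks}
Fix $\theta>0$. With $\phi_L$-probability at least $1-e^{-cL^{3/2}}$, the proportion of blocks that are not $\theta$-regular is at most $\theta$.
\end{lemma}

\begin{proof}
There are of order $L^{3/2}$ blocks. It is therefore enough to show that a block is regular with probability tending to one, uniformly in the configuration outside it.

The density converges in probability to $\rho_0$ under the free measure of the block, and to $\rho_1$ under its wired measure. This gives the first condition. For the second, reveal the clusters of the block that touch its boundary. If they contain no long path, they occupy $O(rb)=o(b^2)$ vertices. The rest of the configuration is dominated by $\phi^0$, and the ergodic theorem applies. The third condition is dual to the second.
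\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
\emph{Upper bound.}
On $A_0$, let $S$ be the sum of $\calP(\mathcal C)$ over the clusters of diameter at least $r$. By Theorem~\ref{thm:hull} and \eqref{moment}, for every $\zeta>0$ and $L$ large,
\begin{equation}\label{S}
\phi_L\big[e^{(1-\zeta)S};A_0\big]\le(1+Ce^{-cr})^{n_L}\le2 .
\end{equation}
A block that contains a long open path lies within distance $2b$ of one of these clusters. Each of the clusters satisfies $\calP(\mathcal C)\ge cr$. By \eqref{iso}, the total area of these blocks is at most
\begin{equation}\label{area}
\sum_{\mathcal C}|\conv\mathcal C|+C\frac{b^2}rS
\le\frac S{w^2}\max_{\mathcal C}\calP(\mathcal C)+CL^{3/8}S .
\end{equation}

Choose $\theta$ small compared with $\varepsilon$, and assume the event of Lemma~\ref{lem:blocks}. If $\alpha\ge a-\varepsilon$, the blocks that contain a long open path have total area at least $(a-2\varepsilon)n_L$. On $A_0$, inequality \eqref{area} then forces
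\[
S\ge L\big(w\sqrt{(a-2\varepsilon)|\Lambda|}-o(1)\big).
\]
Together with \eqref{S}, this gives
\begin{equation}\label{A0}
\phi_L\big[A_0,\ \alpha\ge a-\varepsilon\big]\le\exp\big[-L\big(w\sqrt{(a-2\varepsilon)|\Lambda|}-o(1)\big)\big].
\end{equation}
By \eqref{dual}, the same bound holds for $A_2\cap\{\alpha\le a+\varepsilon\}$, with $1-a$ in place of $a$. Proposition~\ref{prop:A1} handles $A_1$. This proves the upper bound.

\medskip\noindent\emph{Lower bound.}
By Proposition~\ref{prop:A1}, \eqref{distinct} and \eqref{input}, the probability that $\bbT_L$ contains no long open path is bounded away from zero. Fix $\varepsilon>0$, and let $\delta>0$ be much smaller than $\varepsilon$.

Suppose first that $w\sqrt{a|\Lambda|}<\nu_\Lambda$, and let $Q=\sqrt{a|\Lambda|}\,\calW$. A convex set containing two points that differ by $u$ has $\calP\ge\nu(u)$. Hence $LQ^{5\delta}$ embeds in the torus when $\delta$ is small.

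Reveal the clusters that meet the complement of $LQ^{5\delta}$. With probability bounded away from zero, they contain no long path. The conditional law then dominates $\phi^0_{LQ^{4\delta}}$. By Proposition~\ref{prop:lower}, an open circuit surrounds $LQ$ with conditional probability at least $\exp[-L(\calP(Q)+C\delta+o(1))]$. Given the outermost such circuit, there is no long dual-open path inside it, with probability tending to one.

On these events, the blocks outside $LQ^{5\delta}$ contain no long open path, and those inside $LQ$ contain no long dual-open path. So $|\alpha-a|\le\varepsilon$, unless the event of Lemma~\ref{lem:blocks} fails, which has negligible probability. Letting $\delta\to0$ gives
\[
\phi_L\big[|\alpha-a|\le\varepsilon\big]\ge\exp\big[-L\big(w\sqrt{a|\Lambda|}+o(1)\big)\big].
\]
The case $w\sqrt{(1-a)|\Lambda|}<\nu_\Lambda$ follows by duality.

Next, let $a$ be arbitrary, and choose $u\in\Lambda$ with $\nu(u)=\nu_\Lambda$. Repeat the construction with a band of direction $u$ and area $an_L$ in place of $LQ$, and with \eqref{bandlow} in place of Proposition~\ref{prop:lower}. Between the lowest and the highest open circuits, the dual configuration has a free law. By \eqref{bandup}, \eqref{distinct} and \eqref{input}, it contains no long path, with probability tending to one. We obtain the lower bound $e^{-L(\nu_\Lambda+o(1))}$. Altogether, for every $\varepsilon>0$,
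\begin{equation}\label{low}
\phi_L\big[|\alpha-a|\le\varepsilon\big]\ge e^{-L(I(a)+o(1))}.
\end{equation}

\medskip\noindent\emph{The maximum of $I$.}
Let $K$ be the unit ball of $\tau$ and $K^\circ$ its polar. The Wulff shape is a multiple of $K^\circ$ rotated by a quarter turn, and $w^2=4|K^\circ|$. Mahler's inequality gives $|K|\,|K^\circ|\ge8$. Minkowski's theorem on lattice points gives $(\nu_\Lambda/2)^2|K|\le4|\Lambda|$. Hence $w^2|\Lambda|/2\ge\nu_\Lambda^2$, which means that $I(1/2)=\nu_\Lambda$.

\medskip\noindent\emph{Geometry.}
Statement 3 follows by comparing \eqref{low} with \eqref{A0}, its dual version and Proposition~\ref{prop:A1}. Statement 2 is dual to statement 1, which we now prove.

In this case $a<1/2$. Write $\sigma=w\sqrt{a|\Lambda|}$, fix $\zeta>0$, and take $\varepsilon$ small enough. By the same comparison and by \eqref{S}, the following hold with conditional probability tending to one: the event $A_0$ occurs, $S\le(\sigma+\zeta)L$, and the blocks containing a long open path have area at least $(a-2\varepsilon)n_L$.

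By \eqref{area}, some cluster $\mathcal C$ satisfies $\calP(\mathcal C)\ge(\sigma-C\zeta)L$. The other terms of $S$ add up to at most $C\zeta L$. So the other clusters have diameter at most $C\zeta L$, and they contribute at most $C\zeta L^2$ to \eqref{area}. Therefore
\[
\calP(\mathcal C)\le(\sigma+\zeta)L
\qquad\text{and}\qquad
|\conv\mathcal C|\ge(a|\Lambda|-C\zeta)L^2 .
\]
By compactness and the uniqueness of the Wulff shape, $L^{-1}\conv\mathcal C$ is within Hausdorff distance $\eta/2$ of a translate of $\sqrt{a|\Lambda|}\,\calW$ when $\zeta$ is small. Moreover, the blocks that meet $\mathcal C$ cover $\conv\mathcal C$ up to an area $C\zeta L^2$. For $\zeta$ small, every point of $\conv\mathcal C$ is then within distance $\eta L/2$ of $\mathcal C$.
\end{proof}

\subsection{The mixing time}

We use two standard tools. The first is the censoring inequality of Peres and Winkler \cite{PW13}. For a monotone system started from its minimal configuration, suppressing updates according to a deterministic schedule makes the law at any given time stochastically smaller.

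The second is the method of canonical paths \cite{JS89}. Let $G$ be a graph with $O(L^2)$ edges. Suppose that its edges are ordered so that, for each $i$, at most $m$ vertices touch both one of the first $i$ edges and one of the others. Exchanging the first $i$ coordinates of two configurations changes the product of their weights by a factor at most $q^{2m}$. The relaxation time is therefore at most $L^Ce^{Cm}$. It follows that the transition probabilities satisfy
\begin{equation}\label{canon}
P_T(\omega,\omega')\ge\tfrac12\phi_G[\omega']\qquad\text{for }T\ge L^Ce^{Cm}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
\emph{Lower bound.}
Opening one edge in a configuration of $A_0$ gives a configuration of $A_0\cup A_1$. The Dirichlet form of $\mathbf 1_{A_0}$ is thus at most $CL^2\phi_L[A_1]$, whereas its variance is bounded away from zero. Proposition~\ref{prop:A1} gives $\tmix(L)\ge e^{L(\nu_\Lambda-o(1))}$.

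\medskip\noindent\emph{Upper bound.}
We create an ordered band and let it sweep the torus, paying for its two interfaces only once.

Choose $u\in\Lambda$ with $\nu(u)=\nu_\Lambda$. Circuits below are understood to wind in this direction. Heights on the torus are defined modulo $H=L|\Lambda|/|u|$. Fix a large integer $J$, and set $d=H/(J+1)$ and $U_j=B[0,jd]$. The constants $c$ and the terms $o(1)$ may depend on $J$, but $C$ does not.

Start the dynamics from the empty configuration. During successive periods of length $T_0=e^{CL/J}$, allow updates only in the following bands:
\begin{itemize}
\item first in $U_4$;
\item then in $B[(j-1)d,(j+1)d]$, for $j=4,\dots,J-1$;
\item finally in the complement of $B[d,(J-1)d]$.
\end{itemize}

Call the frozen configuration outside the updated band \emph{tame} if at most one of its clusters has diameter larger than $d$. In that case, identify the vertices that it connects, and order the edges of the band along $u$. Then \eqref{canon} applies with $m\le Cd$, so $T_0$ is long enough.

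A frozen configuration in a band is tame if it has no open path of diameter $d$. It is also tame if it has no dual-open path of diameter $cd$, since such a path must separate any two large clusters.

We say that a law $\mu$ \emph{contains} $\pi$ with weight $P$ if
\[
\mu\succeq P\pi'+(1-P)\delta_\emptyset
\qquad\text{for some $\pi'$ with }\|\pi'-\pi\|_{\rm TV}\le e^{-cL}.
\]
The dynamics is monotone, so we may close edges at any stage in order to obtain such bounds.

\medskip\noindent\emph{Step 1: creating the band.}
Let $E_j$ be the event that $B[jd-d/3,jd]$ contains an open circuit. By \eqref{canon} and \eqref{bandlow}, the first period produces, with weight $e^{-L(\nu_\Lambda+o(1))}$, a sample of the free measure on $U_4$ conditioned on $E_4$ and on having an open circuit in $B[0,d/3]$. Let $\Gamma$ be its lowest open circuit, and close all edges below $\Gamma$. We argue conditionally on $\Gamma$ from now on. All the estimates are uniform in $\Gamma$.

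Let $\psi_j$ be the random-cluster measure on the part of $U_j$ above $\Gamma$, with $\Gamma$ open and all other edges closed. Set $\pi_j=\psi_j[\,\cdot\mid E_j]$. The law after the first period contains $\pi_4$ with weight $e^{-L(\nu_\Lambda+o(1))}$. Lemma~\ref{lem:push} gives
\begin{equation}\label{Ej}
\psi_j[E_j]\ge e^{-o(L)}.
\end{equation}
Under $\pi_j$, condition on the highest open circuit. The law between $\Gamma$ and this circuit is the one in which each of the two circuits is wired, and its dual is free. By \eqref{bandup}, \eqref{distinct} and \eqref{input}, this region contains no dual-open path of diameter $cd$, except with probability $e^{-cL}$.

\medskip\noindent\emph{Step 2: moving its upper boundary.}
Suppose that the current law contains $\pi_j$ with weight $P$, where $4\le j<J$. Let $F$ be the part of $U_{j+1}$ that is frozen during the next period.

The highest circuit under $\pi_j$ lies above $F$, and below the highest circuit under $\pi_{j+1}$. Wired measures decrease as the domain grows. So the marginal of $\pi_j$ on $F$ dominates that of $\pi_{j+1}$. By closing edges, we may therefore assume that the frozen configuration $\xi$ has the latter law, up to $e^{-cL}$ in total variation.

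Let $p=e^{-L/J^2}$. Call $\xi$ \emph{good} if it is tame and $\psi_{j+1}[E_{j+1}\mid\xi]\ge2p$. By the end of Step 1 and by \eqref{Ej},
\[
\pi_{j+1}[\xi\text{ is not good}]\le e^{-cL}+\frac{2p}{\psi_{j+1}[E_{j+1}]}\le e^{-c'L}.
\]
For good $\xi$, inequality \eqref{canon} shows that the law at the end of the period is at least $p\,\pi_{j+1}[\,\cdot\mid\xi]$. Thus, for every $\xi$, this law dominates $p\kappa_\xi+(1-p)\delta_\emptyset$, where
\[
\kappa_\xi=\begin{cases}\pi_{j+1}[\,\cdot\mid\xi]&\text{if $\xi$ is good},\\ \delta_\emptyset&\text{otherwise.}\end{cases}
\]
The weight $p$ is the same for all $\xi$, so the errors in total variation simply add. The new law contains $\pi_{j+1}$ with weight $Pp$.

\medskip\noindent\emph{Step 3: closing the torus.}
The last frozen band is $F=B[d,(J-1)d]$. Under $\pi_J$, it lies between $\Gamma$ and the highest circuit. Wiring these two circuits together changes the weight of a configuration only if a dual-open circuit separates them, which has probability at most $e^{-cL}$. Once they are wired together, the law between them dominates that of $\phi_L$. Hence we may assume that $\xi$ has the law of $\phi_L$ restricted to $F$, up to $e^{-cL}$.

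Such a configuration is tame with probability at least $1-e^{-cL}$, by Proposition~\ref{prop:A1}, \eqref{dual}, \eqref{distinct} and \eqref{input}. By \eqref{canon}, the last period produces $\phi_L[\,\cdot\mid\xi]$ with weight $1/2$.

\medskip\noindent\emph{Conclusion.}
We now average over $\Gamma$ and apply the censoring inequality. At time $T_1=(J-2)T_0$, the uncensored dynamics started from $\emptyset$ contains $\phi_L$ with weight
\[
P=\exp\big[-L(\nu_\Lambda+1/J+o(1))\big].
\]
The dynamics is monotone and does not increase the total variation distance to $\phi_L$. At time $kT_1$, its law therefore contains $\phi_L$ with weight $1-(1-P)^k$. Take $k=\lceil L/P\rceil$. Each edge $e$ is then open with probability at least $\phi_L[e\text{ open}]-e^{-cL}$.

For the dynamics started with all edges open, exchange the roles of open and dual-open edges. There are two changes. In Step 1 the two sides of $U_4$ are wired together, which alters probabilities by a factor at most $q$. In Step 3 the law between the two dual circuits is free, so it is dominated by $\phi_L$ without any error. We find that each edge $e$ is open at time $kT_1$ with probability at most $\phi_L[e\text{ open}]+e^{-cL}$.

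In the monotone coupling of all initial conditions, the two extreme chains thus differ at time $kT_1$ with probability at most $CL^2e^{-cL}$. Hence
\[
\tmix(L)\le\exp\big[L(\nu_\Lambda+C/J+o(1))\big].
\]
Letting $J\to\infty$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
In the Edwards--Sokal coupling, given the spins, $|\omega|$ is binomial with parameters $M$ and $p_c$. The event $\big||\omega|-p_cM\big|\ge\varepsilon n_L$ thus has probability at most $2e^{-c\varepsilon^2L^2}$. This gives the first assertion.

Ullrich \cite{Ull14} proved that, on any graph, the spectral gap of the Swendsen--Wang dynamics and that of the single-edge random-cluster dynamics differ by a factor at most polynomial in the number of edges. For both chains, the mixing time and the inverse gap also differ by a polynomial factor. The second assertion therefore follows from Theorem~\ref{thm:mix}.

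Finally, let $\Lambda$ be spanned by $(1,1)$ and $(1,-1)$. By convexity and the symmetries of the lattice,
\[
\nu(u)\ge\tfrac12(|u_1|+|u_2|)\,\nu(1,1),
\]
so that $\nu_\Lambda=\nu(1,1)$. The diagonal correlation length was computed in \cite{DGHMT21}, where it is shown that
\[
\nu(\tfrac12,\tfrac12)=\lambda+2\sum_{k\ge1}\frac{(-1)^k}{k}\tanh(k\lambda).\qedhere
\]
\end{proof}

\end{document}
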